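\documentclass[runningheads,11pt]{llncs}

\usepackage{a4wide}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\ints}{\mathbb{Z}}
\newcommand{\level}{\mathcal{I}}
\newcommand{\Left}{\operatorname{Left}}
\newcommand{\Right}{\operatorname{Right}}

\begin{document}

\title{The Competitive Ratio of First-Fit on Interval Graphs is Five}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{First-Fit on Interval Graphs}
\authorrunning{}
\institute{}

\maketitle

\begin{abstract}
The First-Fit algorithm colors the vertices of a graph one by one, giving
each vertex the smallest positive integer that none of its earlier
neighbors has received. Determining its worst-case performance on interval
graphs is a problem dating back to the 1970s. The best known bounds on the
competitive ratio were an upper bound of $8$, obtained by the column
construction of Pemmaraju, Raman, and Varadarajan, and a lower bound of
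$5$, due to Kierstead, Smith, and Trotter. We close this gap: First-Fit
uses at most $5\omega-2$ colors on every interval graph with maximum clique
size $\omega$, in any order of presentation. Thus, both its strict and its
asymptotic competitive ratio are exactly $5$. The proof uses a new
potential function, defined on sets of points that pierce the intervals.
It also shows that the ratio is exactly $5$ on circular-arc graphs, and
that First-Fit uses at most $5p+3$ colors on graphs of pathwidth $p$, where
the factor $5$ is again optimal.
\end{abstract}

\section{Introduction}

We study the number of colors used by First-Fit on interval graphs. In
online coloring, the vertices of a graph arrive in an order chosen by an
adversary, each with its edges to earlier vertices. Every vertex must
receive a permanent color on arrival, and adjacent vertices must receive
different colors. Colors are positive integers, and {\em First-Fit} always
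chooses the smallest color that is allowed. The largest number of colors
that it uses on a graph, over all orders, is also known as the Grundy
number of the graph. All graphs in this paper are finite and nonempty.

We measure performance by competitive analysis. An algorithm is
{\em $R$-competitive} on a graph class if there is a constant $B$ such that
it uses at most $R\cdot\chi(G)+B$ colors on every graph $G$ of the class,
in every order. Here, $\chi(G)$ is the chromatic number. The infimum of all
such $R$ is the (asymptotic) {\em competitive ratio}. Requiring $B=0$ gives
the {\em strict competitive ratio}.

An {\em interval graph} is the intersection graph of a family of intervals
on a line. Its chromatic number equals its maximum clique size, $\omega$.
The best possible online algorithm is due to Kierstead and
Trotter~\cite{KT81} and needs $3\omega-2$ colors in the worst case. For
input arriving in two batches, Boyar et~al.~\cite{BEFLL16} showed that the
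optimal ratio is $3/2$ if the intervals are given and $2$ if only the graph
is given. For First-Fit, the simplest algorithm for the problem, the exact
ratio has remained open.

\paragraph{Interval graphs.}
The question goes back to a problem of Woodall, studied by
Witsenhausen~\cite{W76} in 1976, and it arose again in the work of Chrobak
and \'Slusarek~\cite{CS88} on dynamic storage allocation.
Kierstead~\cite{K88} was the first to prove that the ratio is finite, with
a bound of $40$, and Kierstead and Qin~\cite{KQ95} lowered this to $25.72$.
Pemmaraju, Raman, and Varadarajan~\cite{PRV04} introduced the column
construction and obtained a bound of $10$. Brightwell, Kierstead, and
Trotter (unpublished, see~\cite{KST16}) and Narayanaswamy and Subhash
Babu~\cite{NB08} observed that this method gives $8$.

A lower bound of $4$ was proven in~\cite{W76,CS88}, and
\'Slusarek~\cite{S93} raised it to $4.45$. Kierstead, Smith, and
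Trotter~\cite{KST16} proved a lower bound of $5$. They also showed that $5$
is the limit of their type of construction, in which each block of
identical intervals is supported by at most two other blocks.

We show that no construction of any type can do better: First-Fit uses at
most $5\omega-2$ colors on every interval graph. Hence, its competitive
ratio is exactly $5$ (Theorem~\ref{thm:interval}), and no single graph
attains this ratio.

Our proof shares one idea with the column construction of~\cite{PRV04}: We
go through the color classes in increasing order, while maintaining a set
of points that meets all remaining intervals. The rules for changing the
set and the accounting are different. Points can be moved and split, as
well as deleted, and progress is measured by a potential function. The
potential is initially below $5\omega$, and it drops by at least one for
each color class. Its coefficients were found by examining the recurrence
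of~\cite{KST16} in the limiting case of ratio $5$, but the proof of the
upper bound does not rely on any earlier result.

\paragraph{Other graph classes.}
Dujmovi\'c, Joret, and Wood~\cite{DJW12} showed that bounds for interval
graphs carry over to graphs of bounded pathwidth. They obtained a bound of
$8(p+1)$ colors for pathwidth $p$, and deduced that First-Fit partitions a
poset of width $w$ without two incomparable chains of size $k$ into at most
$8(2k-3)w$ chains. We improve these bounds to $5p+3$ and $5(2k-3)w-2$,
respectively. The factor $5$ in the first bound is optimal.

For circular-arc graphs, Lekeas~\cite{L12} gave an upper bound of
$9\omega$. We show that the bound $5\omega-2$ holds for this class as well,
so the competitive ratio is again exactly $5$.

\section{Walls and Their Potential}
\label{sec:potential}

In this section, we restate the problem in terms of intervals only, and we
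define the potential function. Throughout, an {\em interval} is a nonempty
finite set of consecutive integers, and $[x,y]$ denotes
$\{z\in\ints \mid x\le z\le y\}$. Every interval graph has a representation
by such intervals.

A {\em wall} of {\em height} $m\ge 1$ is a sequence
$W=(\level_1,\ldots,\level_m)$ of nonempty finite families of intervals,
called {\em levels}, such that for all $i<j$, every interval of $\level_j$
intersects some interval of $\level_i$. The term is borrowed
from~\cite{GL88,KST16}, but we allow intervals of the same level to
intersect. A level {\em covers} a point if one of its intervals contains
the point. The {\em load} of a point $x\in\ints$, denoted $f(x)$, is the
number of levels covering $x$. If First-Fit uses $m$ colors on an interval
graph, then the color classes form a wall of height $m$ with maximum load
$\omega$.

A {\em piercing set} of a wall is a finite set $C\subset\ints$ containing
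at least one point from every interval of every level. Note that a piercing
set always exists and is never empty.

\subsection{The potential function}

Let $f$ be any function from $\ints$ to the nonnegative integers, and let
$C\subset\ints$ be finite and nonempty. For $c\in C$, let $c^-$ and $c^+$
denote the predecessor and the successor of $c$ in $C$, when they exist. We
associate five numbers with $c$. The first is $u(c)=f(c)$, and the others
are
\begin{align}
a(c)&=\min_{x\in[c^-,c]}f(x), &
\lambda(c)&=\min\left\{u(c^-)+\tfrac12\lambda(c^-),\ 2a(c)\right\},
\label{eq:left}\\
b(c)&=\min_{x\in[c,c^+]}f(x), &
\rho(c)&=\min\left\{u(c^+)+\tfrac12\rho(c^+),\ 2b(c)\right\}.
\label{eq:right}
\end{align}
If $c$ has no predecessor, we set $a(c)=\lambda(c)=0$, and if it has no
successor, we set $b(c)=\rho(c)=0$. Thus, $\lambda$ is computed from left
to right. It is a discounted sum of the loads of earlier points of $C$,
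truncated at twice the smallest load in each gap that is crossed. The
numbers $\rho$ are computed in the same way from right to left. We call
$(u,a,b,\lambda,\rho)$ the {\em profile} of $c$, omitting the argument $c$
when it is clear. Every profile satisfies
\begin{equation}
\label{eq:basic}
0\le\lambda\le 2a\le 2u
\qquad\text{and}\qquad
0\le\rho\le 2b\le 2u .
\end{equation}

For each $c\in C$, we define three {\em terms},
\[
T_L(c)=2u+\lambda+b,\qquad
T_R(c)=2u+\rho+a,\qquad
T_M(c)=\frac{7u+2\lambda+2\rho}{3}.
\]
The {\em value} of $c$ and the {\em potential} of $C$ are, respectively,
\[
\varphi(c)=\min\{T_L(c),T_R(c),T_M(c)\}
\qquad\text{and}\qquad
\Phi(f,C)=\max_{c\in C}\varphi(c).
\]
The value is nondecreasing in each entry of the profile. Reflecting the
line exchanges $a$ with $b$, $\lambda$ with $\rho$, and $T_L$ with $T_R$,
and it preserves all values. Hence, every statement below has a mirror
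image, which we use without a separate proof.

As an example, let $f$ be equal to $1$ on an interval containing $C$. If
$C$ has four points, then the numbers $\lambda$ are $0,1,\frac32,\frac74$,
and the values are $3,4,4,3$. As the number of points grows, the potential
tends to $5$.

\begin{lemma}
\label{lemma:range}
We have $\Phi(f,C)\ge 2f(c)$ for every $c\in C$. If $w>0$ and $f(x)\le w$
for all $x$, then $\Phi(f,C)<5w$.
\end{lemma}
\begin{proof}
Each of the three terms is at least $2u$. For the second statement, the
first point of $C$ has $\lambda=0<2w$, and $\lambda(c^-)<2w$ implies
$\lambda(c)\le w+\frac12\lambda(c^-)<2w$. Thus,
$\varphi(c)\le T_L(c)<5w$ for all $c\in C$.
\qed\end{proof}

\subsection{Deleting and moving points}

We will simplify piercing sets using two operations.

\begin{lemma}
\label{lemma:ops}
Neither of the following changes to $C$ increases $\Phi(f,C)$.
\begin{enumerate}
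\item[(i)] Deleting a point $c$, provided that $|C|\ge 2$.
\item[(ii)] Replacing a point $c$ by a point $x$, provided that the
interval with endpoints $x$ and $c$ contains no point of $C\setminus\{c\}$,
and that $f(x)$ is the minimum of $f$ on this interval.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), we show that no entry increases in the profile of any remaining
point. By symmetry, it is enough to consider $a$ and $\lambda$. These are
unchanged to the left of $c$, so assume that $c$ has a successor, $d$. If
$c$ has no predecessor, then $a(d)$ and $\lambda(d)$ become $0$. Otherwise,
in terms of the old profiles, $a(d)$ becomes $\min\{a(c),a(d)\}$, and
$\lambda(d)$ becomes
\[
\min\left\{u(c^-)+\tfrac12\lambda(c^-),\ 2a(c),\ 2a(d)\right\}
=\min\{\lambda(c),2a(d)\}.
\]
By~\eqref{eq:basic}, $\lambda(c)\le u(c)+\frac12\lambda(c)$, so this is at
most the old $\lambda(d)$. To the right of $d$, the numbers $a$ are
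unchanged, and by induction using~\eqref{eq:left}, the numbers $\lambda$ do
not increase.

For (ii), we may assume that $x<c$. The point $x$ takes the place of $c$ in
the ordering of $C$, and $f(x)\le f(c)$. If $c^-$ exists, then $f$ has the
same minimum on $[c^-,x]$ as on $[c^-,c]$. If $c^+$ exists, then the
minimum on $[x,c^+]$ is at most the minimum on $[c,c^+]$.
By~\eqref{eq:left} and~\eqref{eq:right}, all profiles are nondecreasing
functions of the loads of the points and of the minima between consecutive
points, and none of these has increased.
\qed\end{proof}

\section{First-Fit on Interval Graphs}
\label{sec:interval}

We first recall the lower bound, which is due to Kierstead, Smith, and
Trotter.

\begin{lemma}[\cite{KST16}]
\label{lemma:lower}
For every $\varepsilon>0$, there are interval graphs with arbitrarily large
maximum clique size $\omega$ on which First-Fit, for some order, uses at
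least $(5-\varepsilon)\omega$ colors.
\end{lemma}
\begin{proof}
The main theorem of~\cite{KST16} states that, over all interval graphs and
all orders, the supremum of the number of colors used by First-Fit divided
by $\omega$ is at least $5$. To make $\omega$ large, replace each interval
by $N$ copies, presented consecutively. By induction, the copies of an
interval of color $i$ receive the colors $(i-1)N+1,\ldots,iN$. Thus, both
$\omega$ and the number of colors are multiplied by $N$.
\qed\end{proof}

For the matching upper bound, we show that when the first level of a wall
is removed, any piercing set can be changed so that its potential drops by
at least one. In Sections~\ref{sec:reduced}--\ref{sec:drop}, we fix a wall
$W=(\level_1,\ldots,\level_m)$ with $m\ge 2$ and load function $f$. We let
$U$ be the union of the intervals of $\level_1$. The sequence
$W'=(\level_2,\ldots,\level_m)$ is also a wall. Its load function, $f'$,
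equals $f-1$ on $U$ and $f$ elsewhere.

The idea is as follows. A point in $U$ loses one unit of load, so its value
drops. After simplifying the piercing set, every other point has a neighbor
in $U$, say on the left, and on the right, it cannot be followed by two
points outside $U$. If we ignore the truncations and the ends of the
piercing set, this makes $\lambda$ drop by $1$ and $\rho$ by $\frac12$, so
$T_M$ drops by $\frac23(1+\frac12)=1$. The terms $T_L$ and $T_R$ are there
to handle the cases just ignored.

\subsection{Reduced piercing sets}
\label{sec:reduced}

A {\em hole} is a maximal set of consecutive integers disjoint from $U$.
Two of the holes are infinite. For a point $c$ in a hole $H$, we define
\[
\Left(c)=\{x\in H\mid x\le c\}
\qquad\text{and}\qquad
\Right(c)=\{x\in H\mid x\ge c\},
\]
and we let $\alpha(c)$ and $\beta(c)$ denote the minimum of $f$ on
$\Left(c)$ and on $\Right(c)$, respectively. The following lemma is the
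only place where the defining property of a wall is used.

\begin{lemma}
\label{lemma:escape}
If an interval of $W$ contains a point $c\notin U$, then it contains
$\Left(c)$ or $\Right(c)$.
\end{lemma}
\begin{proof}
The interval is not in $\level_1$, so it intersects an interval of
$\level_1$. Hence, it contains both $c$ and a point outside the hole
of~$c$.
\qed\end{proof}

Let $C$ be a piercing set of $W$. A point $c\in C\setminus U$ is
{\em left-supported} if $\Left(c)$ is finite and contains no other point of
$C$. It is {\em right-supported} if the same holds for $\Right(c)$. We say
that $C$ is {\em reduced} if every $c\in C\setminus U$ satisfies the
following conditions.
\begin{enumerate}
\item[(R1)] The point $c$ is left-supported or right-supported (or both).
\item[(R2)] If $c$ is not right-supported, then $\alpha(c)=u(c)$. If $c$ is
not left-supported, then $\beta(c)=u(c)$.
\end{enumerate}

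\begin{lemma}
\label{lemma:reduced}
For every piercing set $C_0$ of $W$, there is a reduced piercing set $C$ of
$W$ with $\Phi(f,C)\le\Phi(f,C_0)$.
\end{lemma}
\begin{proof}
Among the piercing sets with potential at most $\Phi(f,C_0)$, choose $C$
with $|C|$ minimum and, subject to this, with $\sum_{c\in C}f(c)$ minimum.
Consider $c\in C\setminus U$, and call an interval of $W$ {\em private} if
$c$ is its only point in $C$. If $c$ is not right-supported, then no
private interval contains $\Right(c)$, since this set is infinite or
contains another point of $C$. The same holds on the left.

If (R1) fails, then by Lemma~\ref{lemma:escape}, there are no private
intervals. Hence, $C\setminus\{c\}$ is a piercing set, and
Lemma~\ref{lemma:ops}(i) contradicts the choice of $C$.

For (R2), assume that $c$ is not right-supported. Then $c$ is
left-supported, and every private interval contains $\Left(c)$. Replacing
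$c$ by a point $x\in\Left(c)$ with $f(x)=\alpha(c)$ therefore gives a
piercing set. By Lemma~\ref{lemma:ops}(ii), the potential does not
increase, so the choice of $C$ implies that $\alpha(c)=u(c)$. The other
half of (R2) is symmetric.
\qed\end{proof}

From now on, $C$ is a reduced piercing set of $W$. The notation $c^-$,
$c^+$, and all unprimed profiles, terms, and values refer to $(f,C)$.

Consider a left-supported point $c$, and let $z$ be the integer immediately
before $\Left(c)$. Then $z$ is the right endpoint of an interval of
$\level_1$, and this interval contains a point of $C$. Hence, $c^-$ exists
and lies in this interval. We record that, for left-supported $c$,
\begin{equation}
\label{eq:gap}
[c^-,c]=[c^-,z]\cup\Left(c),
\qquad\text{where}\qquad c^-\in[c^-,z]\subseteq U .
\end{equation}
In particular, $a(c)\le\alpha(c)\le u(c)$.

A point $c\in C\setminus U$ is {\em left-good} if it is left-supported and
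at least one of $\alpha(c)=u(c)$ and $a(c)<\alpha(c)$ holds. It is
{\em right-good} if it is right-supported and at least one of
$\beta(c)=u(c)$ and $b(c)<\beta(c)$ holds. If it is neither left-good nor
right-good, it is called a {\em peak}. By (R2), a point supported on only
one side is good on that side. Thus, by (R1), a peak $c$ is supported on
both sides. It is therefore the only point of $C$ in its hole, and it
satisfies
\begin{equation}
\label{eq:peak}
a(c)=\alpha(c)<u(c)
\qquad\text{and}\qquad
b(c)=\beta(c)<u(c).
\end{equation}

\subsection{Removing the first level}
\label{sec:remove}

We now construct a piercing set $C'$ of $W'$. A peak $c$ is {\em split} if
\begin{equation}
\label{eq:split}
\min\{\lambda(c),\rho(c)\}\ \ge\ 2\min\{a(c),b(c)\}.
\end{equation}
In this case, we replace $c$ by two points, a {\em left child}
$x\in\Left(c)$ with $f(x)=a(c)$ and a {\em right child} $y\in\Right(c)$
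with $f(y)=b(c)$. By~\eqref{eq:peak}, such points exist, and $x<c<y$. All
other points of $C$ are {\em kept}. These decisions are all based on the
profiles in $(f,C)$, and the resulting set is $C'$.

By Lemma~\ref{lemma:escape}, an interval of $W$ containing a split peak
contains one of its children. Thus, $C'$ is a piercing set of $W'$. Every
point of $C'$ has a {\em parent} in $C$, where a kept point is its own
parent. We use primes for profiles, terms, and values in $(f',C')$.

\begin{lemma}
\label{lemma:compare}
If $v\in C'$ has parent $c$, then each entry of the profile of $v$ in
$(f',C')$ is at most the corresponding entry of the profile of $c$ in
$(f,C)$.
\end{lemma}
\begin{proof}
Clearly, $u'(v)\le u(c)$. By symmetry, it remains to consider $a$ and
$\lambda$. We use induction from left to right. If $v$ is the first point
of $C'$, then $a'(v)=\lambda'(v)=0$.

If $v$ is a right child, then its predecessor in $C'$ is the left child of
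$c$, so $a'(v)\le\min\{a(c),b(c)\}$. By~\eqref{eq:basic}
and~\eqref{eq:split}, $\lambda'(v)\le 2a'(v)\le\lambda(c)$.

In all other cases, the predecessor $e$ of $v$ in $C'$ has parent $c^-$. We
first check that $a'(v)\le a(c)$. If $v$ is a left child, then
$a'(v)\le f(v)=a(c)$. If $e$ is a right child, then
$a'(v)\le f(e)=b(c^-)=a(c)$. Otherwise, $[e,v]=[c^-,c]$, and the inequality
follows from $f'\le f$. Finally, $u'(e)\le u(c^-)$, and
$\lambda'(e)\le\lambda(c^-)$ by induction, so~\eqref{eq:left} gives
$\lambda'(v)\le\lambda(c)$.
\qed\end{proof}

For the kept points outside $U$, we need stronger inequalities.

\begin{lemma}
\label{lemma:gains}
Let $c$ be a kept, left-supported point. Then
\begin{align}
u(c^-)+\tfrac12\lambda(c^-)&\ \ge\ \lambda'(c)+1, \label{eq:message}\\
\lambda(c)&\ \ge\ \min\{\lambda'(c)+1,\ 2a(c)\}. \label{eq:supported}
\end{align}
If $c$ is left-good, then in addition,
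\begin{align}
a(c)&\ \ge\ \min\{a'(c)+1,\ u(c)\}, \label{eq:gooda}\\
\lambda(c)&\ \ge\ \min\{\lambda'(c)+1,\ 2u(c)\}, \label{eq:goodl}\\
\rho(c)&\ \ge\ \min\{\rho'(c)+\tfrac12,\ 2b(c)\}. \label{eq:goodr}
\end{align}
\end{lemma}
\begin{proof}
By~\eqref{eq:gap}, $c^-\in U$. Hence, $c^-$ is kept, it is the predecessor
of $c$ in $C'$ as well, and $u(c^-)=u'(c^-)+1$. By
Lemma~\ref{lemma:compare},
\[
u(c^-)+\tfrac12\lambda(c^-)\ \ge\ u'(c^-)+\tfrac12\lambda'(c^-)+1
\ \ge\ \lambda'(c)+1 .
\]
This is~\eqref{eq:message}, and~\eqref{eq:supported} follows
from~\eqref{eq:left}.

Now let $c$ be left-good, and let $h$ be the minimum of $f$ on the interval
$[c^-,z]$ of~\eqref{eq:gap}. Then $a(c)=\min\{h,\alpha(c)\}$ and
$a'(c)=\min\{h-1,\alpha(c)\}$, so
\[
a(c)=\min\{a'(c)+1,\ \alpha(c)\}.
\]
If $\alpha(c)=u(c)$, this gives~\eqref{eq:gooda}. If $a(c)<\alpha(c)$, it
gives $a(c)=a'(c)+1$, and again~\eqref{eq:gooda} holds. Since
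$2a'(c)\ge\lambda'(c)$, it follows that
$2a(c)\ge\min\{\lambda'(c)+2,2u(c)\}$. Together with~\eqref{eq:supported},
this proves~\eqref{eq:goodl}.

It remains to prove~\eqref{eq:goodr}. If $c$ has no successor, then
$\rho(c)=b(c)=0$, and we are done. If $c$ is right-supported, the mirror
image of~\eqref{eq:supported} applies. Otherwise, $d=c^+$ exists and lies
in $\Right(c)$. Then $d$ is not left-supported, so it is right-good by (R1)
and (R2). In particular, $d$ is kept and is the successor of $c$ in $C'$.
Applying the mirror image of~\eqref{eq:goodl} to $d$, we get
\[
u(d)+\tfrac12\rho(d)
\ \ge\ \min\left\{u(d)+\tfrac12\rho'(d)+\tfrac12,\ 2u(d)\right\}
\ \ge\ \min\left\{\rho'(c)+\tfrac12,\ 2b(c)\right\},
\]
where the last step uses $u(d)=u'(d)$ and $u(d)\ge b(c)$.
By~\eqref{eq:right}, this proves~\eqref{eq:goodr}.
\qed\end{proof}

\subsection{The drop in potential}
\label{sec:drop}

We bound the new values of the kept points outside $U$, starting with the
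peaks.

\begin{lemma}
\label{lemma:peak}
If $c$ is a kept peak, then $\varphi'(c)+1\le\varphi(c)$.
\end{lemma}
\begin{proof}
All quantities in this proof are evaluated at $c$. Since~\eqref{eq:split}
fails, we may assume by symmetry that $\lambda<2\min\{a,b\}$. In
particular, $\lambda<2a$ and $\lambda<a+b$. A peak is supported on both
sides, so both~\eqref{eq:supported} and its mirror image apply. Since
$\lambda<2a$, we obtain $\lambda\ge\lambda'+1$.

If $\rho<2b$, we also obtain $\rho\ge\rho'+1$. By
Lemma~\ref{lemma:compare}, each of the three terms then drops by at
least~$1$.

Otherwise, $\rho=2b$, and
\[
T_R-T_L=a+b-\lambda>0,
\qquad
T_M-T_L=\frac{u+b-\lambda}{3}>0 .
\]
Thus, $\varphi=T_L\ge T_L'+1\ge\varphi'+1$.
\qed\end{proof}

The value of a good point does not always drop. The next lemma shows that,
in that case, its neighbor in $U$ had a sufficiently large value.

\begin{lemma}
\label{lemma:good}
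If $c$ is left-good, then
$\varphi'(c)+1\le\max\{\varphi(c),\varphi(c^-)\}$.
\end{lemma}
\begin{proof}
Quantities without an argument are evaluated at $c$. Note that $u'=u$. Let
\[
t=\varphi'(c)+1,\qquad s=\lambda'+1,\qquad r=u+\tfrac12\rho .
\]
By~\eqref{eq:basic}, $r\le 2u$, so~\eqref{eq:goodl} implies
\begin{equation}
\label{eq:lsr}
\lambda\ \ge\ \min\{s,r\}.
\end{equation}
From $t\le T_L'+1$, $t\le T_R'+1$, and Lemma~\ref{lemma:compare}, we get
\begin{align}
t&\ \le\ 2u+s+b, \label{eq:t1}\\
t&\ \le\ 2r+a'+1. \label{eq:t2}
\end{align}
By~\eqref{eq:goodr}, we have $\rho\ge 2b$ or $\rho\ge\rho'+\frac12$. If
$\rho\ge 2b$, then~\eqref{eq:t1} gives $t\le u+r+s$. If
$\rho\ge\rho'+\frac12$, then
\[
t\ \le\ T_M'+1\ \le\ \frac{7u+2(s-1)+(2\rho-1)}{3}+1
\ =\ u+r+\frac{r+2s}{3}.
\]
Thus, in either case,
\begin{equation}
\label{eq:t3}
t\ \le\ u+r+\max\left\{s,\ \frac{r+2s}{3}\right\}.
\end{equation}

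{\em Case 1: $s\le r$.} We show that $t\le\varphi(c)$. By~\eqref{eq:lsr},
$\lambda\ge s$, so~\eqref{eq:t1} gives $t\le T_L(c)$. The maximum
in~\eqref{eq:t3} is attained by its second entry, and hence,
\[
t\ \le\ u+\frac{4r+2s}{3}\ \le\ u+\frac{4r+2\lambda}{3}\ =\ T_M(c).
\]
Moreover, \eqref{eq:t3} gives $t\le 2r+u$. Combining this
with~\eqref{eq:t2} and~\eqref{eq:gooda},
\[
t\ \le\ 2r+\min\{a'+1,u\}\ \le\ 2r+a\ =\ T_R(c).
\]

{\em Case 2: $s>r$.} We show that $t\le\varphi(e)$, where $e=c^-$.
Now~\eqref{eq:t3} gives $t\le r+s+u$, and~\eqref{eq:t2} gives
$t\le r+s+a'+1$. Thus, by~\eqref{eq:gooda},
\[
t\ \le\ a+r+s .
\]
We have $u(e)\ge b(e)=a$. By~\eqref{eq:basic} and~\eqref{eq:lsr},
$2a\ge\lambda\ge r$, so $\rho(e)=\min\{r,2a\}=r$. Let
$S=u(e)+\frac12\lambda(e)$. By~\eqref{eq:message}, $S\ge s>r$. Using also
$a(e)\ge\frac12\lambda(e)$, we obtain
\begin{align*}
T_L(e)&=2S+a\ \ge\ a+r+s,\\
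T_R(e)&=2u(e)+r+a(e)\ \ge\ u(e)+r+S\ \ge\ a+r+s,\\
T_M(e)&=u(e)+\frac{4S+2r}{3}\ \ge\ a+r+s .
\end{align*}
Hence, $\varphi(e)\ge t$.
\qed\end{proof}

\begin{lemma}
\label{lemma:step}
For every piercing set $C_0$ of $W$, there is a piercing set $C'$ of $W'$
with $\Phi(f',C')\le\Phi(f,C_0)-1$.
\end{lemma}
\begin{proof}
Let $C$ be given by Lemma~\ref{lemma:reduced}, and construct $C'$ as in
Section~\ref{sec:remove}. It suffices to show that
$\varphi'(v)+1\le\Phi(f,C)$ for every $v\in C'$. Let $c$ be the parent
of~$v$.

If $c\in U$, then $u'(v)=u(c)-1$. If $c$ is split, then $u'(v)\le u(c)-1$
by~\eqref{eq:peak}, since loads are integers. The coefficient of $u$ in
each term is at least $2$, so in both cases, Lemma~\ref{lemma:compare}
gives $\varphi'(v)\le\varphi(c)-2$.

Otherwise, $v=c$ is a kept peak, a left-good point, or a right-good point.
These cases are handled by Lemma~\ref{lemma:peak}, Lemma~\ref{lemma:good},
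and the mirror image of Lemma~\ref{lemma:good}, respectively.
\qed\end{proof}

\subsection{The competitive ratio}

We can now bound the height of any wall in terms of its maximum load.

\begin{theorem}
\label{thm:wall}
A wall with maximum load $w$ has height at most $5w-2$.
\end{theorem}
\begin{proof}
We show by induction on $m$ that every piercing set of a wall of height $m$
has potential at least $m+1$. For $m=1$, the piercing set contains a point
of load $1$, so its potential is at least $2$ by Lemma~\ref{lemma:range}.
The induction step is Lemma~\ref{lemma:step}.

By Lemma~\ref{lemma:range}, the potential is less than $5w$. Thus,
$m+1<5w$, and since $m$ and $w$ are integers, $m\le 5w-2$.
\qed\end{proof}

Applying Theorem~\ref{thm:wall} to the wall formed by the color classes of
First-Fit, and combining it with Lemma~\ref{lemma:lower}, we obtain the
main result:

\begin{theorem}
\label{thm:interval}
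On every interval graph with maximum clique size $\omega$, and for every
order of the vertices, First-Fit uses at most $5\omega-2$ colors. The
strict and the asymptotic competitive ratio of First-Fit on interval graphs
are both exactly $5$.
\end{theorem}

\section{Other Graph Classes}

Theorem~\ref{thm:wall} applies whenever a First-Fit coloring can be turned
into a wall with small loads. We consider two such situations.

\subsection{Graphs of bounded pathwidth}

A graph has {\em pathwidth} at most $p$ if its vertices can be assigned
intervals so that adjacent vertices have intersecting intervals, and no
point lies in the intervals of more than $p+1$ vertices. The reduction in
the following proof is that of~\cite{DJW12}.

\begin{theorem}
\label{thm:pathwidth}
First-Fit uses at most $5p+3$ colors on every graph of pathwidth at most
$p$. No bound of the form $Rp+B$ with constants $R<5$ and $B$ holds for all
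graphs.
\end{theorem}
\begin{proof}
Let $\level_i$ consist of the intervals of the vertices that receive color
$i$. For $i<j$, every vertex of color $j$ has a neighbor of color $i$, so
these families form a wall. Its maximum load is at most $p+1$, and by
Theorem~\ref{thm:wall}, its height is at most $5(p+1)-2$. The second
statement follows from Lemma~\ref{lemma:lower}, since an interval graph has
pathwidth $\omega-1$.
\qed\end{proof}

Partitioning a poset into chains by First-Fit is the same as coloring its
incomparability graph by First-Fit. A poset is
{\em $(\mathbf{k}+\mathbf{k})$-free} if it does not contain two disjoint
chains of size $k$ such that each element of one is incomparable to each
element of the other. It is proven in~\cite{DJW12} that, for $k\ge 2$, the
incomparability graph of such a poset of width $w$ has pathwidth at most
$(2k-3)w-1$. Hence, Theorem~\ref{thm:pathwidth} gives the following.

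\begin{corollary}
For $k\ge 2$, First-Fit partitions every $(\mathbf{k}+\mathbf{k})$-free
poset of width $w$ into at most $5(2k-3)w-2$ chains.
\end{corollary}

\subsection{Circular-arc graphs}

A {\em circular-arc graph} is the intersection graph of a family of arcs of
a circle. We may take the circle to be the integers modulo some $N$, and
each arc to be a nonempty set of consecutive residues.

\begin{theorem}
\label{thm:arcs}
On every circular-arc graph with maximum clique size $\omega$, First-Fit
uses at most $5\omega-2$ colors. Its strict and its asymptotic competitive
ratio on this class are both exactly $5$.
\end{theorem}
\begin{proof}
A {\em lift} of an arc $A$ is an interval that reduction modulo $N$ maps
bijectively onto $A$. Translating a lift by a multiple of $N$ gives another
lift. Hence, if two arcs intersect, then every lift of one intersects some
lift of the other.

Suppose that First-Fit uses $m$ colors. We build a wall from the top down,
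such that $\level_i$ consists of lifts of arcs of color $i$. Let $\level_m$
consist of one lift of an arc of color $m$. For $i=m-1,\ldots,1$, and for
each interval $I$ in $\level_{i+1}\cup\cdots\cup\level_m$, the arc of $I$
intersects an arc of color $i$, and we add to $\level_i$ a lift of the
latter arc that intersects $I$. All levels are finite and nonempty, so the
result is a wall of height $m$.

If $\level_i$ covers a point $x$, then an arc of color $i$ contains
$x\bmod N$. The arcs containing a given residue form a clique, so every
load is at most $\omega$. By Theorem~\ref{thm:wall}, $m\le 5\omega-2$.
Since the chromatic number is at least $\omega$, both ratios are at most
$5$. The lower bound follows from Lemma~\ref{lemma:lower}, since every
interval graph is a circular-arc graph.
\qed\end{proof}

\end{document}
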